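\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gp}{\mathcal{G}_{per}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

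\title[The real analytic Haefliger space]
{The second homology of the real analytic Haefliger space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haefliger proved that the classifying space
$B\overline{\Gamma}{}^{\omega}_1$ for transversely oriented real
analytic foliations of codimension one is aspherical and has perfect
fundamental group. We prove that
$H_2(B\overline{\Gamma}{}^{\omega}_1;\bbZ)=0$, which settles a problem
of Tsuboi. In geometric terms, every such analytic Haefliger structure
on a closed oriented surface bounds. This is the real analytic
counterpart of the theorem of Mather and Thurston that the smooth
classifying space is 2-connected.

The proof uses branched maps from a circle to an interval to lower the
genus of a 2-cycle by a fixed factor, continuously in parameters.
Schauder's fixed point theorem then shows that every 2-cycle bounds.
\end{abstract}

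\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

The homotopy theory of foliations is governed by the classifying spaces
introduced by Haefliger \cite{H2,H3}. For transversely oriented
foliations of codimension one, the smooth space is denoted by
$B\overline{\Gamma}{}^{\infty}_1$ and the real analytic one by
$B\overline{\Gamma}{}^{\omega}_1$.

The two spaces have very different homotopy groups. By the work of
Mather and Thurston \cite{Mather,Th2}, the smooth one is 2-connected.
The analytic one, as Haefliger showed, is a $K(\Pi,1)$ for a nontrivial
perfect group $\Pi$, now called the {\em Haefliger group}. First
homology therefore does not distinguish them. We prove that second
homology does not either:
$$H_2(B\overline{\Gamma}{}^{\omega}_1;\bbZ)=0$$
(Theorem \ref{T:main}). It follows that every transversely oriented
analytic Haefliger structure of codimension one on a closed oriented
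surface extends over a compact oriented 3-manifold, and that the plus
construction of $B\overline{\Gamma}{}^{\omega}_1$ is 2-connected.

\vspace{0.1in}
\noindent$\blacktriangleright$ What was known?
\vspace{0.1in}

The vanishing of $H_1$ goes back to the beginnings of the subject
\cite{H1,H2,H3}; see also Jekel \cite{Jekel}. The problem of
determining $H_2$ was put forward by Tsuboi \cite{Tsuboi}. It is the
first case of the question, recorded as open by Kitano, Mitsumatsu and
Morita \cite{KMM1}, whether
$B\overline{\Gamma}{}^{\omega}_1\to B\overline{\Gamma}{}^{\infty}_1$ is
a homology isomorphism.

The closest earlier work we know of is the recent paper \cite{KMM2} of
the same three authors. They bound the 2-cycles given by linear
foliations of the torus by explicit chains in the affine group, and use
these chains to split Thurston's Godbillon-Vey surjection
$H_3(B\overline{\Gamma}{}^{\omega}_1;\bbZ)\to\bbR$ \cite{Th1}. For
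framed {\em holomorphic} structures of codimension one, Haefliger and
Sithanantham \cite{HS} proved that the classifying space is
2-connected. In that case, as in the smooth case, one only has to deal
with spheres. In the real analytic case spheres carry no information,
and one has to deal with surfaces of every genus.

\vspace{0.1in}
\noindent$\blacktriangleright$ What takes the place of cut-off
functions?
\vspace{0.1in}

In the smooth theory one cuts a diffeomorphism into pieces with small
supports. This is not possible for analytic maps. What we use instead
is a {\em fold}: a two-to-one map from the circle onto an interval $J$,
such as the cosine. An analytic diffeomorphism of $J$ lifts along a
fold to an analytic diffeomorphism of the circle, and the two are
conjugate in $\Pi$.

Now take one diffeomorphism $\beta$ that preserves six disjoint
intervals. It has six lifts to the circle. By analytic continuation,
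any one of them determines the other five. Nevertheless, they are
independent enough for us to solve {\em two} equations in the
diffeomorphism group of the circle with the {\em one} unknown $\beta$.
A free unknown can be introduced into a surface at the cost of one
handle, and each equation solved removes a handle. In this way six
handles are traded for five.

Repeating this, we lower the genus of a 2-cycle by as large a factor as
we like. That leaves room to add any given homology class and still
come back to the family of cycles we started from. We obtain a
continuous self-map of a compact convex set of cycles which shifts the
homology class of every cycle by the given class. This map has a fixed
point, so the given class is zero.

\vspace{0.1in}
\noindent$\blacktriangleright$ Structure of the paper
\vspace{0.1in}

We work with central extensions of $\Pi$ and products of commutators
rather than with surfaces. Part 1 sets this up. Section \ref{S:review}
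states the results that we quote. Section \ref{S:families} contains two
lemmas on families of analytic maps. In Section \ref{S:extensions} we
use Herman's simplicity theorem to lift germs canonically to any
central extension of $\Pi$, and we reduce the problem to showing that
this lift is multiplicative. Studying the classifying space through
groups of germs and of interval maps is in the spirit of Jekel
\cite{Jekel} and Greenberg \cite{Greenberg}.

Part 2 contains the main argument. Folds are introduced in Section
\ref{S:folds}, and the two equations are solved in Section
\ref{S:equations}. The method there, extending a map over one bump at a
time until the remainder is compact, is modeled on Cartan's
factorization lemma \cite{Cartan} and Grauert's bumping method
\cite{Grauert}. In Section \ref{S:reduction} we trade six commutators
for five. The main theorem and its consequences are in Section
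\ref{S:main}.

\section{Notation and conventions}\label{S:notation}

Diffeomorphisms of intervals, and their germs, are real analytic and
increasing. A diffeomorphism of a closed interval is analytic on a
neighborhood of it. Composition is written as juxtaposition, and
$[a,b]=aba^{-1}b^{-1}$. We put $T_a(x)=x+a$ and $\lambda_a(x)=ax$.

The group of germs at $0$ of diffeomorphisms fixing $0$ is denoted by
$G$. If $g$ fixes $p\in\bbR$, then $g|_p\in G$ is the germ at $0$ of
$T_{-p}\,g\,T_p$. For $k=1,2$, the group of diffeomorphisms of $[0,k]$
is denoted by $\D_k$.

We fix the interval $I=[0,\frac18]$. A {\em marking} is a finite subset
of $I$ that contains $0$.

For an open set $U$, we write $B(U)$ for the Banach space of bounded
holomorphic functions on $U$, and $B^0(U)$ for the subspace of those
that are continuous on the closure. A map is {\em real} if it commutes
with complex conjugation. Neighborhoods in $\bbC$ of real intervals are
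taken convex and symmetric under conjugation. For such a $U$ and a
finite set $P\subset U\cap\bbR$, we write $B_P(U)$ for the affine
Banach space of real maps $\id+\xi$, $\xi\in B(U)$, that fix every
point of $P$.

We put $S(s)=\{\theta\in\bbC \mid |\im\theta|<s\}$. Functions on $S(s)$
always have period $2\pi$, and maps $\id+\xi$ with $\xi\in B(S(s))$ are
called {\em periodic}. Accordingly, $S(s)$ and its subsets are taken
modulo $2\pi$, and are viewed in the Riemann sphere through
$z=e^{\sqrt{-1}\,\theta}$. Complex conjugation in $\theta$ becomes the
inversion $\iota(z)=1/\bar z$.

\part{Preliminaries}

\section{Quick review of the Haefliger group}\label{S:review}

This section lists what we need from the literature, apart from
textbook results such as the theorems of Runge, Mergelyan and Schauder.

\subsection{The group}

Let $\Gamma=\overline{\Gamma}{}^{\omega}_1$ be the groupoid of germs of
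diffeomorphisms between open intervals of $\bbR$, with the sheaf
topology, and let $\Pi=\pi_1(B\Gamma)$. Covering spaces of $B\Gamma$
correspond to covering spaces of $\bbR$ with an action of $\Gamma$.
Since $\bbR$ is simply connected, this gives the following standard
description of $\Pi$ (see \cite{H3} and \cite{BH}, Chapter
III.$\mathcal{G}$).

\begin{prop}\label{P:presentation}
There is a locally constant homomorphism of groupoids $\Gamma\to\Pi$,
$\gamma\mapsto\cl{\gamma}$, through which every locally constant
homomorphism from $\Gamma$ to a group factors uniquely.
\end{prop}

In particular, all germs of a diffeomorphism $g$ between two intervals
have the same class, which we denote by $\cl{g}$. If $g$ fixes $p$,
then $\cl{g|_p}=\cl{T_p}^{-1}\cl{g}\cl{T_p}$.

\begin{thm}[Haefliger \cite{H2,H3}; see also \cite{Jekel}]
\label{T:Haefliger}
The space $B\Gamma$ is a $K(\Pi,1)$, and $\Pi$ is perfect.
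\end{thm}

\begin{thm}[Herman \cite{Herman}]\label{T:Herman}
The group of orientation preserving real analytic diffeomorphisms of
the circle is simple.
\end{thm}

\begin{cor}\label{C:perfect}
For $k>0$, the group of diffeomorphisms of $\bbR$ that commute with
$T_k$ is perfect.
\end{cor}

\begin{proof}
Its quotient by the subgroup generated by $T_k$ is perfect by Theorem
\ref{T:Herman}. The element $T_k$ lies in a copy of the perfect group
$\widetilde{\mathrm{SL}}_2(\bbR)$.
\end{proof}

\subsection{Dependence on parameters}

\begin{thm}[Ahlfors-Bers \cite{AB}]\label{T:AB}
Fix three points of the Riemann sphere. For every Beltrami coefficient
$\mu$ with $\|\mu\|_\infty<1$ there is a unique quasiconformal
homeomorphism of the sphere with coefficient $\mu$ that fixes the three
points. It depends continuously on $\mu\in L^\infty$ in the uniform
topology, and its value at each point is a holomorphic function of
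$\mu$.
\end{thm}

We call this homeomorphism the {\em solution} for $\mu$. Recall also
that if two quasiconformal maps $f$ and $h$ have the same coefficient
on an open set $U$, then $fh^{-1}$ is holomorphic on $h(U)$.

\begin{lem}\label{L:holomorphic}
Let $U$ be connected, and let $x\mapsto f_x$ be a bounded map from an
open subset of a complex Banach space to $B(U)$. If $x\mapsto f_x(z)$
is holomorphic for all $z$ in some nonempty open subset of $U$, then
$x\mapsto f_x$ is holomorphic.
\end{lem}

\begin{proof}
The Taylor coefficients of $f_x$ at a point of the subset are
holomorphic in $x$. The Taylor series converges, uniformly in $x$, on
every closed disc in $U$ centered at that point. So the hypothesis
spreads to all $z\in U$. The Cauchy estimates in $x$ are then uniform
in $z$, which gives the claim.
\end{proof}

In particular, composition and inversion of maps near the identity are
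holomorphic operations, provided we shrink the domain slightly.

\section{Families of analytic maps}\label{S:families}

Since the proof ends with a fixed point argument, all constructions
have to depend continuously on parameters. In this section we introduce
the two kinds of families that we use, and prove one lemma about each.

\subsection{Small families}

Let $X$ be a metric space with a base point $o$.

\begin{defn}\label{D:small}
Let $K\subset\bbR$ be a compact interval and $P\subset K$ a finite set.
A {\bf small family} on $K$ fixing $P$ is a continuous map
$x\mapsto g_x$ from a neighborhood of $o$ to $B_P(U)$, for some
neighborhood $U$ of $K$ in $\bbC$, such that $g_o=\id$. We identify two
families if they agree after shrinking both neighborhoods.

For a marking $P$, the small families on $I$ fixing $P$ form a group
under composition, denoted by $\G(P)$. Using periodic maps on strips
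$S(s)$ in the same way, we obtain a group $\Gp(P)$.
\end{defn}

We drop $(X,o)$ from the notation. Restriction to a neighborhood of $I$
is a homomorphism $\Gp(P)\to\G(P)$.

\begin{ex}\label{E:tautological}
Take $X=B_P(U)^n$ and $o=(\id,\dots,\id)$. The $n$ coordinates are
small families. We call them the {\em tautological} families.
\end{ex}

The next lemma is a version with parameters of the fact that all
analytic circles are isomorphic. The proof is the usual quasiconformal
one.

\begin{lem}\label{L:uniformization}
Let $k\in\{1,2\}$, let $P$ be a marking, and let $w\in\G(P)$. There is
a small family $u$ on $[0,k+\frac18]$, fixing $P+\{0,\dots,k\}$, such
that $w=u|_k\,(u|_0)^{-1}$. Each $u|_j$, $0\le j\le k$, is the germ at
$0$ of an element of $\G(P)$.
\end{lem}

\begin{proof}
Choose $0<\delta<\frac1{100}$ so that $w$ is defined on the
$4\delta$-neighborhood of $I$. Let $\omega\colon\bbR\to[0,1]$ be
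smooth, equal to $0$ on $(-\infty,-2\delta]$ and to $1$ on
$[-\delta,\infty)$. On the rectangle
$R=\{-\delta<\re z<k+\frac18+\delta,\ |\im z|<\delta\}$ put
$$f(z)=z+\omega(\re z-k)\cdot(w-\id)(z-k).$$
For parameters near $o$, this map is $C^1$-close to the identity. It
equals $\id$ for $\re z\le k-2\delta$, and $T_kwT_{-k}$ for
$\re z\ge k-\delta$.

Let $\mu$ be the $T_k$-invariant Beltrami coefficient that agrees with
that of $f$ on $R\cap\{k-2\delta\le\re z\le k-\delta\}$ and vanishes
outside the translates of this set. No other translate meets $R$. Let
$h$ be the solution for $\mu$ fixing $0$, $k$ and $\infty$. It is real,
by uniqueness. It commutes with $T_k$, because $hT_kh^{-1}$ is a fixed
point free automorphism of $\bbC$ sending $0$ to $k$.

Let $q$ be a real trigonometric polynomial of period $k$ with
$p+q(p)=h(p)$ for all $p\in P+\{0,\dots,k-1\}$, chosen to depend
linearly on the values $h(p)-p$. Put $u=fh^{-1}(\id+q)$. This map is
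holomorphic on a fixed neighborhood of $[0,k+\frac18]$, and it is a
small family by Theorem \ref{T:AB}. It agrees with $f$, hence with the
identity, on $P+\{0,\dots,k\}$. Since $h^{-1}(\id+q)$ commutes with
$T_k$, we have $T_{-k}uT_k=wu$ near $I$.
\end{proof}

\subsection{Families of germs}

A {\bf family of germs} over a metric space $X$ is a map $X\to G$ that
comes from a continuous map $X\to B(U)$, for some disc $U$ around $0$.
When $X$ is compact these families form a group. The same is true of
families defined near a base point, if we allow the neighborhood to
shrink.

A change of charts brings any compact family of germs close to the
identity, and also makes it fix any given marking. Let $\Delta$ be the
disc $|z|<\frac14$.

\begin{lem}\label{L:charts}
Let $v$ and $w$ be families of germs over a compact space $X$, let $P$
be a marking, and let $\ep>0$. There are $\chi_x\in\D_2$, $x\in X$,
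fixing $1$, such that
$$v^\natural=(\chi|_2)^{-1}\,v\,\chi|_1
\qquad\text{and}\qquad
w^\natural=(\chi|_1)^{-1}\,w\,\chi|_0$$
come from continuous maps of $X$ to the $\ep$-ball around $\id$ in
$B_P(\Delta)$.
\end{lem}

\begin{proof}
Put $g_0=\lambda_b$, $g_1=w\lambda_b$ and $g_2=vw\lambda_b$. For $b>0$
small and all $x\in X$, these maps are defined and injective on
$|z|<\frac12$, and $|g_j|,|g_j'|<\frac1{10}$ there. Let $K$ be the
union of $[0,2]$ with the closed discs of radius $\frac13$ around $0$,
$1$ and $2$. On the discs define $m(j+z)=j+g_j(z)$. Extend $m'$ over
each of the two gaps as an affine function plus a multiple of a fixed
nonnegative bump function, choosing the multiple so that $m$ extends to
a $C^1$ map of $[0,2]$. The multiple is positive, since $m$ has to
increase by more than $\frac45$ across the gap. Thus $m'$ is continuous
on $K$, holomorphic in its interior, positive on $[0,2]$, and depends
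continuously on $x$.

By Mergelyan's theorem and a partition of unity on $X$, we can
approximate $m'$ uniformly on $X\times K$ by a continuous family of
real polynomials of bounded degree. Integrate from $0$, and add a
Lagrange polynomial so that the result $\chi$ agrees with $m$ on
$P+\{0,1,2\}$. Then $\chi$ and $\chi'$ are as close as we like to $m$
and $m'$ on $K$. So $\chi$ lies in $\D_2$ and fixes $1$, and
$v^\natural$ and $w^\natural$ are defined on $\Delta$ and are as close
as we like to $g_2^{-1}vg_1=\id$ and $g_1^{-1}wg_0=\id$. They fix $P$,
because $\chi|_j=g_j$ on $P$.
\end{proof}

\begin{cor}\label{C:uniformization}
Let $k\in\{1,2\}$. Every $w\in G$ has the form $u|_k\,(u|_0)^{-1}$ with
$u\in\D_k$.
\end{cor}

\begin{proof}
By Lemma \ref{L:uniformization}, applied to a tautological family, this
holds for all $w$ that are close enough to the identity on the disc
$|z|<\frac15$. By Lemma \ref{L:charts} with $v=1$, it therefore holds
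for $(\chi|_k)^{-1}w\,\chi|_0$, for some $\chi\in\D_k$. Now replace $u$
by $\chi u$.
\end{proof}

\section{Central extensions of the Haefliger group}\label{S:extensions}

For the rest of the paper we fix a central extension
$$1\to A\to E\to\Pi\to1$$
and a lift $t\in E$ of $\cl{T_1}$. Our aim is to show that the
extension splits. Note that $\Pi$ acts on $E$ by conjugation, and that
a commutator in $E$ depends only on the images of its entries in $\Pi$.
The groups $A$ and $E$ carry no topology, and functions with values in
them are not required to be continuous.

\subsection{The canonical lift of a germ}

If $\tilde u\in E$ is a lift of $\cl{u}$, we write
$\tilde u_j=t^{-j}\tilde u\,t^j$. When $u$ fixes $j$, this is a lift of
$\cl{u|_j}$.

\begin{defn}\label{D:sigma}
Let $k\in\{1,2\}$ and $w\in G$. Write $w=u|_k\,(u|_0)^{-1}$ with
$u\in\D_k$, and put $\sigma_k(w)=\tilde u_k\tilde u_0^{-1}$. This is a
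lift of $\cl{w}$. We call $\sigma=\sigma_1$ the {\bf canonical lift}.
\end{defn}

\begin{prop}\label{P:sigma}
The maps $\sigma_k\colon G\to E$ have the following properties.
\begin{itemize}
\item[$\mathbf{i.}$] They are well defined, and $\sigma_k(1)=1$.
\item[$\mathbf{ii.}$] For $\chi\in\D_k$ we have
$\sigma_k\big(\chi|_k\,w\,(\chi|_0)^{-1}\big)
=\tilde\chi_k\,\sigma_k(w)\,\tilde\chi_0^{-1}$.
\item[$\mathbf{iii.}$] If $u\in\D_2$ fixes $1$, then
$\sigma_2\big(u|_2\,(u|_0)^{-1}\big)
=\sigma\big(u|_2\,(u|_1)^{-1}\big)\,\sigma\big(u|_1\,(u|_0)^{-1}\big)$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of part {\em ($\mathbf{i}$)}]
The element $\tilde u_k\tilde u_0^{-1}=[t^{-k},\tilde u]$ does not
depend on the lift $\tilde u$. Any other choice of $u$ has the form
$uy$, with $y\in\D_k$ and $y|_k=y|_0$. Such a $y$ extends to a
diffeomorphism of $\bbR$ commuting with $T_k$. On the group of these
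diffeomorphisms, $y\mapsto[t^{-k},\tilde y]$ is a homomorphism to $A$,
so it is trivial by Corollary \ref{C:perfect}. Hence
$[t^{-k},\tilde u\tilde y]=[t^{-k},\tilde u]$.

\vspace{0.1in}
\noindent{\em Proof of part} ($\mathbf{ii}$). Replace $u$ by $\chi u$
in the definition.

\vspace{0.1in}
\noindent{\em Proof of part} ($\mathbf{iii}$). Both $u$ and
$T_{-1}uT_1$ restrict to elements of $\D_1$, and $\tilde u_1$ lifts the
class of the latter. So the right hand side is
$\tilde u_2\tilde u_1^{-1}\cdot\tilde u_1\tilde u_0^{-1}$.
\end{proof}

For $v,w\in G$ we define elements of $A$ by
$$d(v,w)=\sigma(v)\sigma(w)\sigma(vw)^{-1},\qquad
e(v,w)=\sigma(v)\sigma(w)\sigma_2(vw)^{-1}.$$
They are related by
\begin{equation}\label{eq:de}
d(v,w)=e(v,w)\,e(vw,1)^{-1}.
\end{equation}
The reason for introducing $e$ is that it is invariant under changes of
charts.

\begin{cor}\label{C:invariance}
If $\chi\in\D_2$ fixes $1$, then
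$e\big((\chi|_2)^{-1}v\,\chi|_1,\ (\chi|_1)^{-1}w\,\chi|_0\big)=e(v,w)$.
\end{cor}

\begin{proof}
By Proposition \ref{P:sigma}.$\mathbf{ii}$, the three factors of the
left hand side are $\tilde\chi_2^{-1}\sigma(v)\tilde\chi_1$,
$\tilde\chi_1^{-1}\sigma(w)\tilde\chi_0$ and
$\tilde\chi_0^{-1}\sigma_2(vw)^{-1}\tilde\chi_2$. Their product is a
conjugate of the central element $e(v,w)$.
\end{proof}

\subsection{A criterion for splitting}

\begin{prop}\label{P:criterion}
If $d(v,w)=1$ for all $v,w\in G$, then $E\to\Pi$ splits.
\end{prop}

\begin{proof}
By hypothesis $\sigma$ is a homomorphism. Taking
$\tilde u=\sigma(u|_0)$ in Definition \ref{D:sigma}, we get
$\sigma(u|_0)\,t=t\,\sigma(u|_1)$ for $u\in\D_1$. For $a>0$ put
$t_a=\sigma(\lambda_a)\,t\,\sigma(\lambda_a)^{-1}$, a lift of
$\cl{T_a}$. For a diffeomorphism $u$ defined near $x$, let
$u_{(x)}\in G$ be the germ of $T_{-u(x)}uT_x$. If $u$ maps $[0,a]$ onto
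$[0,b]$, the relation above for $\lambda_b^{-1}u\lambda_a\in\D_1$ reads
\begin{equation}\label{eq:slide}
\sigma(u_{(0)})\,t_a=t_b\,\sigma(u_{(a)}).
\end{equation}

Given $a,b>0$, choose a diffeomorphism $u\colon[0,2]\to[0,a+b]$ with
$u(1)=a$. Applying \eqref{eq:slide} to the two halves of $u$, and then
to $u$ itself, gives
$$\sigma(u_{(0)})\,t_1^2=t_at_b\,\sigma(u_{(2)}),\qquad
\sigma(u_{(0)})\,t_2=t_{a+b}\,\sigma(u_{(2)}).$$
So $t_at_b=c\,t_{a+b}$, where $c=t_1^2t_2^{-1}\in A$ is independent of
$a$ and $b$. Replace every $t_a$ by $c^{-1}t_a$. This preserves
\eqref{eq:slide}, and now $a\mapsto t_a$ extends to a homomorphism
$\bbR\to E$.

For a germ $\gamma\in\Gamma$ from $x$ to $y$, put
$s(\gamma)=t_y\,\sigma(T_{-y}\gamma T_x)\,t_{-x}$. This is a
homomorphism of groupoids lifting $\gamma\mapsto\cl{\gamma}$. By
\eqref{eq:slide}, applied to $T_{-g(x)}gT_x$, it takes the same value
on the germs at $x$ and at $x'>x$ of any diffeomorphism $g$ defined on
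$[x,x']$. So it is locally constant, and Proposition
\ref{P:presentation} gives the splitting.
\end{proof}

\subsection{Length}

We measure the complexity of a family of elements of $A$ in two ways:
by the length of a word in canonical lifts, and by a number of
commutators.

\begin{defn}\label{D:length}
A function $z\colon X\to A$ has {\bf length} at most $N$ if there are
families of germs $g_1,\dots,g_N$ over $X$ and signs $\ep_j=\pm1$ such
that
$$g_1^{\ep_1}\cdots g_N^{\ep_N}=1\qquad\text{and}\qquad
z=\sigma(g_1)^{\ep_1}\cdots\sigma(g_N)^{\ep_N}.$$
\end{defn}

Length is subadditive under products, and is unchanged by inversion.
For a tuple $\mathbf{a}=(a_1,b_1,\dots,a_n,b_n)$ in $G$ we put
$$\kappa(\mathbf{a})=\prod_{i=1}^n[\sigma(a_i),\sigma(b_i)]\cdot
\sigma\Big(\prod_{i=1}^n[a_i,b_i]\Big)^{-1}\in A.$$
We apply $\sigma$ and $\kappa$ to small families by taking germs at
$0$. If $\mathbf{a}$ is a tuple of families of germs, then
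$\kappa(\mathbf{a})$ has length at most $4n+1$. The next proposition
goes in the opposite direction.

\begin{prop}\label{P:expand}
Let $P$ be a marking and $N\ge1$. There is a neighborhood $U$ of $I$ in
$\bbC$ with the following property. For every $\ep>0$, every compact
$X$ and every $z\colon X\to A$ of length at most $N$, there is a
continuous map $\Phi$ from $X$ to the $\ep$-ball around the identity in
$B_P(U)^{16N}$ such that $z=\kappa\circ\Phi$.
\end{prop}

Thus $z$ is expressed by $8N$ commutators. Before proving this, we
treat small families.

\begin{lem}\label{L:merge}
Let $g_1,\dots,g_n\in\G(P)$ satisfy $g_1^{\ep_1}\cdots g_n^{\ep_n}=1$.
There is $\mathbf{a}\in\G(P)^{2n}$ such that
$\sigma(g_1)^{\ep_1}\cdots\sigma(g_n)^{\ep_n}=\kappa(\mathbf{a})$ near
$o$.
\end{lem}

\begin{proof}
Let $v,w\in\G(P)$. Write $v=u|_1\,(u|_0)^{-1}$ as in Lemma
\ref{L:uniformization}, and put $w'=u|_1\,w\,(u|_0)^{-1}$ and
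$w''=(u|_1)^{-1}w\,u|_0$. Since $\sigma(v)=\tilde u_1\tilde u_0^{-1}$,
Proposition \ref{P:sigma}.$\mathbf{ii}$ gives
$$\sigma(w)\sigma(v)=[\sigma(w),\sigma(u|_1)]\,\sigma(w'),\qquad
\sigma(w)\sigma(v)^{-1}=[\sigma(u|_1),\sigma(w'')]\,\sigma(w'').$$
The same identities hold in $\G(P)$ with $\sigma$ erased.

Let $z$ be the word in the statement. Starting from $w=1$, apply these
identities once for each letter of $z^{-1}$. We obtain
$z^{-1}=C\,\sigma(w)$, where $C$ is a product of $n$ commutators of
canonical lifts of elements of $\G(P)$, and the corresponding product
in $\G(P)$ is $w^{-1}$. As $z$ is central, $z=C^{-1}\sigma(w)^{-1}$,
which has the required form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:expand}]
Let $(v_j,w_j)$, $1\le j\le 2N$, be the tautological families over
$Y=B_P(\Delta)^{4N}$. Near the base point of $Y$ consider the function
$$z_0=\prod_{j\le N}e(v_j,w_j)\cdot\prod_{j>N}e(v_j,w_j)^{-1}.$$
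By Lemma \ref{L:uniformization} with $k=2$ and Proposition
\ref{P:sigma}.$\mathbf{iii}$, we have
$\sigma_2(v_jw_j)=\sigma(v_j')\sigma(w_j')$ for some
$v_j',w_j'\in\G(P)$ with $v_j'w_j'=v_jw_j$. So $z_0$ is a word as in
Lemma \ref{L:merge}, with $8N$ letters. Hence there are a neighborhood
$U$ of $I$ and a continuous map $\mathbf{a}$ from a neighborhood of the
base point of $Y$ to $B_P(U)^{16N}$, preserving base points, such that
$z_0=\kappa\circ\mathbf{a}$. So far nothing depends on $\ep$, $X$ or
$z$.

Now let $z$ be as in Definition \ref{D:length}, and put
$h_j=g_1^{\ep_1}\cdots g_j^{\ep_j}$. The element
$\sigma(h_{j-1})\sigma(g_j)^{\ep_j}\sigma(h_j)^{-1}$ equals
$d(h_{j-1},g_j)$ if $\ep_j=1$, and $d(h_j,g_j)^{-1}$ if $\ep_j=-1$. The
product of these $N$ elements is $z$. By \eqref{eq:de}, $z$ is a
product of $N$ functions $e(v,w)$ and $N$ functions $e(v,w)^{-1}$, for
various families of germs $v$ and $w$. Apply Lemma \ref{L:charts} and
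Corollary \ref{C:invariance} to each of the $2N$ pairs. We get a
continuous map $y\colon X\to Y$, with image as close to the base point
as we like, such that $z=z_0\circ y$. Take $\Phi=\mathbf{a}\circ y$.
\end{proof}

\part{Folding}

\section{Folds}\label{S:folds}

Throughout Sections \ref{S:folds}--\ref{S:reduction} we fix a marking
$Q$, which we also regard as a subset of the circle $\bbR/2\pi\bbZ$. In
this section we construct six folds and a new marking $P$, and we study
the vector fields obtained by pulling back along the folds.

\subsection{Construction}\label{SS:construction}

Let $\bT$ be a closed equilateral hyperbolic triangle in the unit disc,
centered at the origin, with angles $\pi/4$. Let $s_1,s_2,s_3$ be its
closed sides. Let $\tau_i$ be the composite of $\iota$ with the
inversion in the circle that contains $s_i$. This is a holomorphic
involution of the sphere. It preserves the unit circle and reverses its
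orientation, and it agrees with $\iota$ on $s_i$. Any two of the
$\tau_i$ generate a dihedral group of order $8$.

We rotate $\bT$ so that the following holds:
\begin{itemize}
\item[($\ast$)] no nontrivial element of the group generated by
$\tau_1,\tau_2$, or of the group generated by $\tau_2,\tau_3$, sends a
point of $Q$ to a point of $Q$.
\end{itemize}
This excludes only finitely many angles. Indeed, if $g$ is such an
element and $g(q-\alpha)=q'-\alpha$ for infinitely many angles
$\alpha$, then $g$ is a rotation about the origin. But $g$ either
reverses the orientation of the circle or is a rotation about a vertex
of $\bT$.

The geodesic through $s_i$ cuts off an open arc of the circle, on the
side away from the origin, and $|\tau_i'|>1$ on this arc. The three
arcs cover the circle, since every ray from the origin crosses a side
of $\bT$. So we can choose closed arcs $L_1,L_2,L_3$ covering the
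circle with
\begin{equation}\label{eq:expanding}
|\tau_i'|>1\quad\text{on } L_i.
\end{equation}

Let $\zeta_i$ be an automorphism of the disc that carries $s_i$ into
$(-1,1)$ and the midpoint of $s_i$ to $0$. In the coordinate $\zeta_i$,
the involution $\tau_i$ is $\zeta_i\mapsto1/\zeta_i$, and the quotient
map is $\frac12(\zeta_i+1/\zeta_i)$. For $i=4,5,6$, the symbols $s_i$,
$\tau_i$, $L_i$ and $\zeta_i$ mean the same as for $i-3$.

\begin{defn}\label{D:fold}
Fix disjoint closed intervals $J_1,\dots,J_6$ in the interior of $I$.
The {\bf fold} $F_i$ is the map $\frac12(\zeta_i+1/\zeta_i)$ followed
by the increasing affine map from $[-1,1]$ to $J_i$. We put
$$P=\{0\}\cup\bigcup_{i=1}^6\big(\partial J_i\cup F_i(Q)\big).$$
\end{defn}

Thus $F_i$ is a double cover of the sphere, branched over
$\partial J_i$, with covering involution $\tau_i$. As a function of
$\theta$ it is real, and it maps $\bbR$ onto $J_i$. By ($\ast$), it has
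no critical point in $Q$.

Choose disjoint closed discs $\Omega_i$, centered on the real axis,
such that $\Omega_i$ contains $J_i$ in its interior and misses $0$ and
$F_i(s_i)$. We call $s>0$ {\em admissible} if the closure of $S(s)$
misses $\bT$ and is mapped by each $F_i$ into the interior of
$\Omega_i$. All small $s$ are admissible.

\subsection{Lifting along a fold}

\begin{lem}\label{L:lift}
Let $U$ be a bounded open neighborhood of $J_i$ that contains the image
under $F_i$ of the closure of $S(s)$. Let $g=\id+\xi$, where
$\xi\in B(U)$ is small and vanishes on $\partial J_i$. There is a
unique $\vf_i(g)\in\id+B^0(S(s))$ close to the identity with
$$F_i\,\vf_i(g)=g\,F_i.$$
The map $\vf_i$ is holomorphic and preserves reality. Its derivative at
the identity is $\xi\mapsto F_i^*\xi=(\xi\circ F_i)/F_i'$.
\end{lem}

\begin{proof}
Use the coordinates $\zeta=\zeta_i$ and $x=\frac12(\zeta+1/\zeta)$. The
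function $h(x)=(g(x)^2-1)/(x^2-1)$ is holomorphic and close to $1$. The
map
$$\zeta\mapsto g(x)+\tfrac12(\zeta-1/\zeta)\sqrt{h(x)}$$
is a lift of $g$, because changing the sign of the square root gives
the reciprocal. The only other lift is its composite with $\tau_i$. The
remaining statements follow from the formula and from uniqueness.
\end{proof}

By uniqueness, $\vf_i$ respects composition. If $g$ fixes $p\in J_i$
and is close to the identity, then $\vf_i(g)$ fixes the points of
$F_i^{-1}(p)$. So we obtain homomorphisms
$$\vf_i\colon\G(P)\to\Gp(Q),\qquad i=1,\dots,6.$$

\subsection{A density lemma}

\begin{lem}\label{L:density}
Let $s$ be admissible, and let $B^0_Q\subset B^0(S(s))$ be the subspace
of functions that vanish on $Q$. As $\rho$ ranges over the polynomials
that vanish on $P$, the pairs
$$\big(F_1^*\rho+F_2^*\rho+F_3^*\rho,\ \
F_4^*\rho+F_5^*\rho+F_6^*\rho\big)$$
form a dense subspace of $B^0_Q\times B^0_Q$.
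\end{lem}

\begin{proof}
We identify a function $\xi$ with the vector field
$\xi(\theta)\,\partial_\theta$ on the annulus $S(s)$. Then $F_i^*$ is
the pull-back of vector fields. Let $V_i$ be the space of
$\tau_i$-invariant rational vector fields on the sphere with poles in
$s_i\cup\iota s_i$.

An element of $V_i\cap B^0_Q$ is $F_i^*\rho_i$ for a rational function
$\rho_i$ that is holomorphic near $\Omega_i$ and vanishes on
$P\cap\Omega_i$. Given such $\rho_1,\dots,\rho_6$, divide them by
$\prod_{p\in P}(x-p)$ and apply Runge's theorem. This gives one
polynomial $\rho$, vanishing on $P$, that approximates $\rho_i$ on
$\Omega_i$ for every $i$. Then $F_i^*\rho$ approximates $F_i^*\rho_i$.
So it is enough to show that the spaces $V_i\cap B^0_Q$, $i=1,2,3$,
span a dense subspace of $B^0_Q$.

Let $\alpha$ be a continuous linear functional on $B^0(S(s))$ that
vanishes on these three spaces. We show that $\alpha$ is a linear
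combination of evaluations at points of $Q$.

\vspace{0.1in}
\noindent{\em Removing the marked points.} For each $i$ there is a
combination $\nu_i$ of evaluations at points of $Q$ that agrees with
$\alpha$ on $V_i$. Let $v$ be the common vertex of $s_1$ and $s_2$. A
rational field with poles in $\{v,\iota v\}$, averaged over the group
generated by $\tau_1$ and $\tau_2$, lies in $V_1\cap V_2$. By ($\ast$),
such averages take arbitrary values on $Q$. Hence $\nu_1=\nu_2$, and
likewise $\nu_2=\nu_3$. After subtracting $\nu_1$, we may assume that
$\alpha$ vanishes on $V_1$, $V_2$ and $V_3$. We must then show that
$\alpha=0$.

\vspace{0.1in}
\noindent{\em A quadratic differential.} The space $V_i$ contains the
holomorphic field $(\zeta_i^2-1)\,\partial_{\zeta_i}$, whose zeros are
the endpoints of the geodesic through $s_i$. These three fields are
linearly independent, because in the Klein model the three lines bound
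a triangle and so are not concurrent. Thus $\alpha$ vanishes on all
holomorphic vector fields on the sphere.

A field whose only pole is a simple pole at $w$ is determined, up to a
holomorphic field, by its polar part. This polar part lies in the
tensor square of the tangent line at $w$. Therefore
$$\mathfrak{q}=\alpha\Big(\frac{\partial_z}{z-w}\Big)\,dw^2$$
is a holomorphic quadratic differential on the complement of the closed
annulus, independent of the choice of the M\"obius coordinate $z$. If
$\xi$ is such a field and $w\in s_i$, then $\xi+\tau_i^*\xi\in V_i$. So
$\mathfrak{q}+\tau_i^*\mathfrak{q}$ vanishes along $s_i$, hence near
$s_i$.

Glue $\bT$ to $\iota\bT$ along their sides, using the $\tau_i$ as
transition maps. The result is a Riemann surface of genus zero; near a
vertex it is the quotient of a disc by a rotation of order $4$. The
differentials $\mathfrak{q}$ on $\bT$ and $-\mathfrak{q}$ on $\iota\bT$
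fit together to give a quadratic differential that is holomorphic away
from the three vertices. It is integrable, so its poles are simple. A
nonzero quadratic differential on the sphere has at least four poles,
counted with multiplicity. Hence $\mathfrak{q}=0$ on both components of
the complement of the annulus. The fields $\partial_z/(z-w)$ span a
dense subspace of $B^0(S(s))$, so $\alpha=0$.
\end{proof}

\section{Two equations in one unknown}\label{S:equations}

This section is devoted to the proof of the following proposition,
which is the main analytic result of the paper.

\begin{prop}\label{P:equations}
For any $k_1,\dots,k_6\in\Gp(Q)$ there is $\beta\in\G(P)$ such that
$$k_3\,\vf_3(\beta)\,k_2\,\vf_2(\beta)\,k_1\,\vf_1(\beta)=1
\qquad\text{and}\qquad
k_6\,\vf_6(\beta)\,k_5\,\vf_5(\beta)\,k_4\,\vf_4(\beta)=1.$$
\end{prop}

Lemma \ref{L:density} says that the linearized equations have dense
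range. To get exact solutions, we parametrize $\beta$ so that the
equations become a compact perturbation of the identity. This needs
some preparation.

\subsection{Extending over one bump}

Fix $\eta>0$ such that $2\eta$ is admissible and the families $k_i$ are
defined on $S(2\eta)$. By \eqref{eq:expanding}, there are $\Lambda>1$
and a complex neighborhood of each $L_i$ on which $F_i$ is injective
and $|\im\tau_i(\theta)|\ge\Lambda^2|\im\theta|$. Take $\delta>0$, and
put
$$\delta'=\Lambda\delta,\qquad \ep=(\delta'-\delta)/20.$$
Let $R_i$ be the closed $10\ep$-neighborhood of the rectangle
$L_i^+=\{\re\theta\in L_i,\ |\im\theta|\le\delta'\}$. We take $\delta$
so small that $R_i$ lies in $S(\eta/2)$ and in the above neighborhood
of $L_i$. Since $\Lambda^2\delta>\delta'+10\ep$, we have
\begin{equation}\label{eq:mirror}
\tau_i\big(R_i\setminus S(\delta)\big)\cap S(\delta'+10\ep)=\emptyset.
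\end{equation}
The set $K_i=F_i\big(R_i\setminus S(\delta)\big)$ is a compact subset
of $\Omega_i$. It misses the real axis, because $F_i$ is real and is
injective on the symmetric set $R_i$.

Let $Z_0$ be the closure of $S(\delta)$, and put
$Z_i=Z_{i-1}\cup L_i^+$ for $i=1,2,3$. Then $Z_3$ is the closure of
$S(\delta')$. We write $Z_i^r$ for the open $r\ep$-neighborhood of
$Z_i$.

\begin{lem}\label{L:bump}
Let $1\le i\le3$ and $3\le r\le10$. To every $g\in\id+B(Z_{i-1}^r)$
close to the identity one can attach a Beltrami coefficient $\mu$
supported in $K_i$ and a map $g^+\in\id+B(Z_i^{r-2})$ such that
$$g=g^+\,\vf_i(h)\quad\text{near the real axis,}$$
where $h$ is the solution for $\mu$ fixing $\partial J_i$ and $\infty$.
The pair $(\mu,g^+)$ depends holomorphically on $g$, is compatible with
complex conjugation, and equals $(0,\id)$ for $g=\id$. The same holds
with $K_{i+3}$, $J_{i+3}$ and $\vf_{i+3}$ in place of $K_i$, $J_i$ and
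$\vf_i$.
\end{lem}

\begin{proof}
Write $g=\id+\xi$. Fix a smooth real-valued function $\omega$,
symmetric under conjugation, with compact support in $Z_{i-1}^r$ and
equal to $1$ on $Z_{i-1}^{r-1}$. For small $\xi$, the map
$f=\id+\omega\xi$ is $C^1$-close to the identity. Let $\mu_0$ be equal
to its Beltrami coefficient
$\bar\partial(\omega\xi)/\big(1+\partial(\omega\xi)\big)$ on $R_i$, and
to zero elsewhere. Then $\mu_0$ is supported in
$R_i\setminus S(\delta)$ and depends holomorphically on $\xi$. Let
$\mu$ be its push-forward by the injective map $F_i|_{R_i}$.

Since $h$ fixes the branch points and $\infty$, it has a unique lift
$\psi$ along $F_i$ that fixes the poles of $F_i$. This lift also fixes
the two critical points, and its coefficient is
$\mu_0+\tau_i^*\mu_0$. By Theorem \ref{T:AB}, it tends uniformly to the
identity as $\xi\to0$. On a fixed strip around the real axis it equals
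$\vf_i(h)$.

By \eqref{eq:mirror}, the coefficient of $\psi$ on $S(\delta'+10\ep)$
is $\mu_0$. The set $Z_i^{r-1}$ lies in this strip and in
$Z_{i-1}^{r-1}\cup R_i$, so $f$ and $\psi$ have the same coefficient on
it. Therefore $g^+=f\psi^{-1}$ is holomorphic on $\psi(Z_i^{r-1})$,
which contains $Z_i^{r-2}$ for small $\xi$, and $g^+-\id$ is uniformly
bounded there. Near the real axis $g^+=g\,\vf_i(h)^{-1}$, and this
depends holomorphically on $\xi$. Now apply Lemma \ref{L:holomorphic}.
\end{proof}

\subsection{Solving the equations}

\begin{proof}[Proof of Proposition \ref{P:equations}]
We regard $k=(k_1,\dots,k_6)$ as a parameter, ranging over the periodic
maps on $S(2\eta)$ that fix $Q$ and are close to the identity. It is
enough to find $\beta$ as a continuous function of real $k$, with
values in some $B_P(U)$, equal to the identity when all $k_i$ are.

\vspace{0.1in}
\noindent{\em The unknowns.} Put $D=Z_0^{10}=S(\delta+10\ep)$, and note
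that its closure lies in $S(\delta')$. Let
$$\bbE=B^0(D)^2\times B^0(S(\eta))^6.$$
Adding the identity to each coordinate, we regard a small element of
$\bbE$ as a tuple of periodic maps $(g,g^*,\ell_1,\dots,\ell_6)$. Let
$\mathcal{P}$ be a finite dimensional complex vector space, spanned by
real polynomials that vanish on $P$, to be chosen below. The unknowns
are the tuple above and a small $\rho\in\mathcal{P}$.

\vspace{0.1in}
\noindent{\em Construction of $\beta$.} Apply Lemma \ref{L:bump} three
times, with $(i,r)=(1,10)$, $(2,7)$ and $(3,4)$, to write
$$g=g_1\psi_1,\qquad
\ell_1g_1\ell_1^{-1}=g_2\psi_2,\qquad
\ell_2g_2\ell_2^{-1}=g_3\psi_3.$$
Here $\psi_i=\vf_i(h_i)$, and $h_i$ is the solution for a coefficient
$\mu_i$ supported in $K_i$. The maps $g_1$, $g_2$ and $g_3$ are defined
on $Z_1^8$, $Z_2^5$ and $Z_3^2=S(\delta'+2\ep)$, which leaves room for
the conjugations. Multiplying out, we find that near the real axis
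\begin{equation}\label{eq:H}
\ell_3\psi_3\,\ell_2\psi_2\,\ell_1\psi_1=H^{-1}g,
\qquad\text{where}\quad H=\ell_1^{-1}\ell_2^{-1}g_3\,\ell_3^{-1}.
\end{equation}
The map $H$ is defined on $S(\delta')$. In the same way, $g^*$ and
$\ell_4,\ell_5,\ell_6$ give $\mu_i$, $h_i$ and $\psi_i$ for $i=4,5,6$,
and a map $H^*$.

Let $h$ be the solution for $\mu_1+\dots+\mu_6$ fixing $0$, $1$ and
$\infty$. Let $q$ be the polynomial of degree less than $|P|$ for which
$(\id+q)\circ h$ fixes $P$. We put
$$\beta=(\id+\rho)\circ(\id+q)\circ h.$$
This map fixes $P$, and it is holomorphic on a fixed neighborhood $U$
of $I$ that misses all the $K_i$. On $\Omega_i$ the maps $h$ and $h_i$
have the same coefficient. So $\beta_i=\beta h_i^{-1}$ is holomorphic
on a fixed disc slightly smaller than $\Omega_i$, and it fixes
$\partial J_i$. Hence $\vf_i(\beta_i)$ is defined on $S(2\eta)$, and
near the real axis
\begin{equation}\label{eq:beta}
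\vf_i(\beta)=\vf_i(\beta_i)\,\psi_i.
\end{equation}
By Theorem \ref{T:AB} and Lemmas \ref{L:holomorphic}, \ref{L:lift} and
\ref{L:bump}, the maps
$$\beta\ \text{on}\ U,\qquad H,H^*\ \text{on}\ S(\delta'),\qquad
k_i\vf_i(\beta_i)\ \text{on}\ S(3\eta/2)$$
depend holomorphically on the unknowns and on $k$. They all equal the
identity at the origin.

\vspace{0.1in}
\noindent{\em The system.} Let $\mathcal{T}\subset B^0(D)$ be a
complement to the functions vanishing on $Q$, spanned by real
trigonometric polynomials. Consider the equations
\begin{equation}\label{eq:system}
g-H\in\mathcal{T},\qquad g^*-H^*\in\mathcal{T},\qquad
\ell_i-k_i\vf_i(\beta_i)=0\quad(1\le i\le6).
\end{equation}
Suppose they hold. By \eqref{eq:beta} we have
$k_i\vf_i(\beta)=\ell_i\psi_i$. So, by \eqref{eq:H},
$$k_3\,\vf_3(\beta)\,k_2\,\vf_2(\beta)\,k_1\,\vf_1(\beta)=H^{-1}g.$$
The left hand side fixes $Q$, so $g-H$ vanishes on $Q$. As it lies in
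$\mathcal{T}$, it is zero. This gives the first equation of the
proposition, and the second follows in the same way.

\vspace{0.1in}
\noindent{\em Solving the system.} The left hand sides of
\eqref{eq:system} define a holomorphic map $\Psi$, depending on $k$,
from a neighborhood of the origin in $\bbE\times\mathcal{P}$ to
$\bbE/(\mathcal{T}\times\mathcal{T})$. Let $\Psi'$ be its derivative at
the origin, for $k$ the identity. The terms $H$, $H^*$ and
$k_i\vf_i(\beta_i)$ are defined on strips strictly wider than those of
$g$, $g^*$ and $\ell_i$. By Montel's theorem, they contribute compact
operators. So $\Psi'|_{\bbE}$ is the identity plus a compact operator,
followed by the quotient map. In particular it is Fredholm.

When $g=g^*=\id$, all the $\mu_i$ vanish, whatever the $\ell_i$ are.
Then $\beta_i=\id+\rho$ and $H=\ell_1^{-1}\ell_2^{-1}\ell_3^{-1}$, and
similarly for $H^*$. Therefore
$$\Psi'(0,0,\xi_1,\dots,\xi_6;\rho)=
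\big(\xi_1+\xi_2+\xi_3,\ \xi_4+\xi_5+\xi_6,\
(\xi_i-F_i^*\rho)_{1\le i\le 6}\big).$$
Let $\rho$ range over all polynomials vanishing on $P$. For any $\rho$,
we can give the last six coordinates prescribed values by choosing the
$\xi_i$. By Lemma \ref{L:density}, we can then approximate any values
of the first two, modulo $\mathcal{T}$, by choosing $\rho$. So these
vectors are dense in $\bbE/(\mathcal{T}\times\mathcal{T})$. The image
of $\Psi'|_{\bbE}$ is closed and has finite codimension. Hence we can
choose $\mathcal{P}$ so that $\Psi'$ is surjective. Its kernel is then
finite dimensional.

All our constructions commute with complex conjugation, so the same is
true on the real subspaces. The implicit function theorem now gives a
real solution of \eqref{eq:system} that depends continuously on real
$k$ and is the origin when $k$ is the identity. The corresponding
$\beta$ is the required small family.
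\end{proof}

\section{Reducing the number of commutators}\label{S:reduction}

We return to the central extension $E$. The main result of this section
is the following. The markings $Q$ and $P$ are as in Section
\ref{S:folds}; recall that $P$ depends only on $Q$.

\begin{prop}\label{P:reduction}
For every $m\ge1$ and every $\mathbf{a}\in\G(P)^{12m}$, there is
$\mathbf{a}'\in\G(Q)^{10m}$ such that the function
$\kappa(\mathbf{a})\,\kappa(\mathbf{a}')^{-1}$ has length at most $200$
on a neighborhood of the base point.
\end{prop}

Thus $6m$ commutators are replaced by $5m$, with an error whose length
does not depend on $m$. We need three lemmas.

\subsection{Folding in the extension}

Let $\hG(P)$ be the group of pairs $(g,\hat g)$, where $g\in\G(P)$ and
$\hat g$ is the germ at $o$ of a function $X\to E$ such that $\hat g_x$
lifts $\cl{g_x}$. It is a central extension of $\G(P)$. Define
$\hG_{per}(Q)$ in the same way. For a pair in either group, and also
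for a family of germs $g$ with a lift $\hat g$, we put
$$\nu(g,\hat g)=\hat g\,\sigma(g|_0)^{-1}.$$
This is a function with values in $A$. On a product of commutators,
$\nu$ equals $\kappa$ of the tuple of entries. For any elements
$W_1,\dots,W_n$, the ratio of $\nu(W_1\cdots W_n)$ and
$\nu(W_1)\cdots\nu(W_n)$ has length at most $n+1$.

\begin{lem}\label{L:transport}
Each $\vf_i$ lifts to a homomorphism
$\hat\vf_i\colon\hG(P)\to\hG_{per}(Q)$ such that
$\nu(\hat\vf_i(W))\,\nu(W)^{-1}$ has length at most $26$ for every
$W\in\hG(P)$.
\end{lem}

\begin{proof}
The point $p=F_i(0)$ belongs to $P$ and to the interior of $J_i$.
Choose a real $q>0$ with $F_i(q)=p$ and $F_i'(q)>0$, and let $c\in G$
be the germ of $T_{-p}F_iT_q$. For $g\in\G(P)$, the map $\vf_i(g)$
fixes $q$, and $\vf_i(g)|_q=c^{-1}\,g|_p\,c$. Therefore
$$\cl{\vf_i(g)}=\gamma\,\cl{g}\,\gamma^{-1},\qquad\text{where}\quad
\gamma=\cl{T_q}\cl{c}^{-1}\cl{T_p}^{-1}\in\Pi.$$
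As $\gamma$ does not depend on $g$, the formula
$\hat\vf_i(g,\hat g)=(\vf_i(g),\gamma\hat g\gamma^{-1})$ defines a
homomorphism.

To estimate the length, consider two operations on lifted families of
germs.
\begin{itemize}
\item[$\mathbf{a.}$] Conjugate $(g,\hat g)$ by a fixed $b\in G$. This
multiplies $\nu$ by the function
$\sigma(b)\sigma(g)\sigma(b)^{-1}\sigma(bgb^{-1})^{-1}$, which has
length at most $4$.
\item[$\mathbf{b.}$] For a family $u$ in $\D_1$ such that $u|_0$ and
$u|_1$ are families of germs, replace $(u|_0,\hat u)$ by
$(u|_1,t^{-1}\hat u\,t)$. By Definition \ref{D:sigma}, this multiplies
$\nu$ by
$\sigma\big(u|_1\,(u|_0)^{-1}\big)\sigma(u|_0)\sigma(u|_1)^{-1}$, which
has length at most $3$.
\end{itemize}
We pass from $(g|_0,\hat g)$ to $(g|_p,\cl{T_p}^{-1}\hat g\cl{T_p})$ by
conjugating by $\lambda_p^{-1}$, applying ($\mathbf{b}$), and
conjugating by $\lambda_p$. This costs at most $11$. Conjugating by
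$c^{-1}$ costs at most $4$. Passing from $\vf_i(g)|_q$ back to
$\vf_i(g)|_0$ again costs at most $11$.
\end{proof}

\subsection{Six commutators for five}

The following identities are of a standard kind. They express the
addition and the removal of a handle on a surface.

\begin{lem}\label{L:identities}
The following hold in any group.
\begin{itemize}
\item[$\mathbf{i.}$] Let $a_1,b_1,\dots,a_6,b_6$ and $x$ be arbitrary.
Put $x_0=x$, $x_i=b_ix_{i-1}b_i^{-1}$ and $g_i=[x_{i-1}a_i,b_i]$, for
$1\le i\le6$. Then $[a_1,b_1]\cdots[a_6,b_6]=g_1\cdots g_6\,g_7$, where
$g_7$ is a commutator.
\item[$\mathbf{ii.}$] If $x_1x_2x_3$ is central, then
$[x_1,y_1][x_2,y_2][x_3,y_3]$ is a product of two commutators.
\end{itemize}
\end{lem}

\begin{proof}[Proof of part {\em ($\mathbf{i}$)}]
We have $g_i=x_{i-1}[a_i,b_i]\,x_i^{-1}$. So, if $g=g_1\cdots g_6$,
then $[a_1,b_1]\cdots[a_6,b_6]=x^{-1}gx_6$, and
$g_7=g^{-1}x^{-1}g\cdot x_6$. This is a conjugate of $x^{-1}$ times a
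conjugate of $x$, hence a commutator.

\vspace{0.1in}
\noindent{\em Proof of part} ($\mathbf{ii}$). Changing $x_3$ by a
central element, we may assume $x_1x_2x_3=1$. Each $[x_i,y_i]$ is $x_i$
times a conjugate of $x_i^{-1}$. Moving the $x_i$ to the left, we write
the product as a product of conjugates of $x_1^{-1}$, $x_2^{-1}$ and
$x_3^{-1}=x_1x_2$. So it is a product of conjugates of $x_1^{-1}$,
$x_2^{-1}$, $x_1$ and $x_2$, in this order. Interchange the two middle
factors, conjugating one by the other. The first two factors now form a
commutator, and so do the last two.
\end{proof}

For convenience we put $\hat\vf_7=\hat\vf_1$.

\begin{lem}\label{L:sixfive}
Let $W\in\hG(P)$ be a product of $6m$ commutators. There is a
factorization $W=W_1\cdots W_7$ in $\hG(P)$ such that
$\hat\vf_1(W_1)\cdots\hat\vf_7(W_7)$ is a product of $5m$ commutators
in $\hG_{per}(Q)$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Suppose
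$W=W_1\cdots W_7$ has been factored as required, and consider
$W'=W\,[a_1,b_1]\cdots[a_6,b_6]$. Put
$$V_i=\hat\vf_i(W_i),\qquad W_{>i}=W_{i+1}\cdots W_7,\qquad
V_{>i}=V_{i+1}\cdots V_7.$$
Let $\beta\in\G(P)$, to be chosen in a moment, and let $x\in\hG(P)$ be
a lift of $\beta^{-1}$. Let $g_1,\dots,g_7$ be as in Lemma
\ref{L:identities}.$\mathbf{i}$, and put
$$W_i'=W_i\,W_{>i}\,g_i\,W_{>i}^{-1},\qquad
g_i'=V_{>i}^{-1}\,\hat\vf_i\big(W_{>i}\,g_i\,W_{>i}^{-1}\big)\,V_{>i}.$$
Multiplying out gives
$$W_1'\cdots W_7'=W\,g_1\cdots g_7=W',\qquad
\hat\vf_1(W_1')\cdots\hat\vf_7(W_7')=V_1\cdots V_7\;g_1'\cdots g_7'.$$
It remains to choose $\beta$ so that $g_1'\cdots g_7'$ is a product of
five commutators.

Each $g_i'$ is a commutator. For $i\le6$, the image in $\Gp(Q)$ of its
first entry has the form
$$y_i=c_i\,\vf_i(\beta)^{-1}\,c_i',$$
where $c_i,c_i'\in\Gp(Q)$ {\em do not depend on} $\beta$. After
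inverting and conjugating, the equations $y_1y_2y_3=1$ and
$y_4y_5y_6=1$ become those of Proposition \ref{P:equations}, with
$k_1=(c_1'c_2)^{-1}$, $k_2=(c_2'c_3)^{-1}$, $k_3=(c_3'c_1)^{-1}$, and
similarly for $k_4,k_5,k_6$. Let $\beta$ be a solution. By Lemma
\ref{L:identities}.$\mathbf{ii}$, each of $g_1'g_2'g_3'$ and
$g_4'g_5'g_6'$ is a product of two commutators. Together with $g_7'$,
this makes five.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:reduction}]
Lift the entries of $\mathbf{a}$ to $\hG(P)$, and let $W$ be the
corresponding product of $6m$ commutators, so that
$\kappa(\mathbf{a})=\nu(W)$. Factor $W$ as in Lemma \ref{L:sixfive},
and write $V=\hat\vf_1(W_1)\cdots\hat\vf_7(W_7)$ as a product of $5m$
commutators. Let $\mathbf{a}'$ be the tuple of their entries,
restricted to $I$, so that $\kappa(\mathbf{a}')=\nu(V)$. Compare, in
turn,
$$\nu(W),\qquad\prod_{i=1}^7\nu(W_i),\qquad
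\prod_{i=1}^7\nu(\hat\vf_i(W_i)),\qquad\nu(V).$$
Using Lemma \ref{L:transport}, we see that the three ratios have
lengths at most $8$, $7\cdot26$ and $8$. The sum is less than $200$.
\end{proof}

\section{The vanishing theorem}\label{S:main}

We now combine Propositions \ref{P:expand} and \ref{P:reduction}.

\begin{thm}\label{T:main}
Every central extension of the Haefliger group $\Pi$ splits, and
$$H_2(B\overline{\Gamma}{}^{\omega}_1;\bbZ)=0.$$
\end{thm}

\begin{proof}
Let $E$ be a central extension as before, and let $v,w\in G$. By
Proposition \ref{P:criterion}, to prove that $E$ splits it is enough to
show that $d(v,w)=1$.

Put $P_{20}=\{0\}$. For $j=20,19,\dots,1$, let $P_{j-1}$ be the marking
that Definition \ref{D:fold} attaches to $Q=P_j$. Put $P=P_0$,
$n=6^{20}$ and $N=n/8$. Let $U$ be the neighborhood of $I$ that
Proposition \ref{P:expand} attaches to $P$ and $N$, and let $U'$ be a
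neighborhood of $I$ that is relatively compact in $U$.

Start with the tautological tuple over $Y=B_P(U')^{2n}$, and apply
Proposition \ref{P:reduction} twenty times. The number of commutators
drops from $6^{20}$ to $5^{20}$. So, on a neighborhood $Y_0$ of the
base point of $Y$, the function $\kappa$ has length at most
$$4\cdot5^{20}+1+20\cdot200.$$
Since $(6/5)^{20}>38$, this number is less than $N-3$.

Let $X$ be the closed $\ep$-ball around the identity in $B_P(U)^{2n}$.
We regard it, by restriction, as a subspace of $Y$. It is convex, and
it is compact by Montel's theorem. We take $\ep$ so small that
$X\subset Y_0$. The constant function $d(v,w)$ has length at most $3$.
Hence the function $x\mapsto\kappa(x)\,d(v,w)$ on $X$ has length at
most $N$. Since $16N=2n$, Proposition \ref{P:expand} gives a continuous
map $\Phi\colon X\to X$ such that
$$\kappa(\Phi(x))=\kappa(x)\,d(v,w)\qquad\text{for all }x\in X.$$
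By Schauder's theorem, $\Phi$ has a fixed point. Therefore $d(v,w)=1$.

We have shown that $H^2(\Pi;A)=0$ for every abelian group $A$ with
trivial action. By the universal coefficient theorem,
$\Hom(H_2(\Pi;\bbZ),A)=0$ for all $A$, so $H_2(\Pi;\bbZ)=0$. The result
follows from Theorem \ref{T:Haefliger}.
\end{proof}

\begin{cor}\label{C:bound}
Let $\Sigma$ be a closed oriented surface with a
$\overline{\Gamma}{}^{\omega}_1$-structure. There is a compact oriented
3-manifold with boundary $\Sigma$ over which the structure extends.
\end{cor}

\begin{proof}
In degree two, oriented bordism coincides with integral homology. So
the classifying map of the structure extends over a compact oriented
3-manifold with boundary $\Sigma$. The structure induced on the
boundary is concordant to the given one \cite{H3}. Attach the
concordance as a collar.
\end{proof}

This applies to every transversely oriented analytic foliation of the
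torus. It also applies to every homomorphism from $\pi_1(\Sigma)$ to
the group of germs $G$, or to the group of increasing analytic
diffeomorphisms of $\bbR$. The extension is a Haefliger structure, and
may have singularities.

\begin{cor}\label{C:plus}
The plus construction $(B\overline{\Gamma}{}^{\omega}_1)^+$ is
2-connected, and
$$\pi_3\big((B\overline{\Gamma}{}^{\omega}_1)^+\big)\cong
H_3(B\overline{\Gamma}{}^{\omega}_1;\bbZ).$$
The natural map
$B\overline{\Gamma}{}^{\omega}_1\to B\overline{\Gamma}{}^{\infty}_1$ is
an isomorphism on integral homology in degrees at most two.
\end{cor}

\begin{proof}
Since $\Pi$ is perfect, the plus construction is simply connected and
has the homology of $B\overline{\Gamma}{}^{\omega}_1$. The first two
statements follow from Theorem \ref{T:main} and the Hurewicz theorem.
The last one holds because $B\overline{\Gamma}{}^{\infty}_1$ is
2-connected \cite{Mather,Th2}.
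\end{proof}

\begin{rem}
We do not know whether the natural map is a homology isomorphism in
higher degrees. Our argument relies on counting commutators, and so is
specific to degree two.
\end{rem}

\end{document}
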